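# Hermitian-symplectic Calabi–Yau manifolds are Kähler, and the generalized Kähler Calabi conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact complex manifold with semipositive anticanonical bundle is Kähler if its complex structure is tamed by a symplectic form. This settles the Streets–Tian conjecture for such manifolds in every dimension, in particular when the canonical bundle is trivial. We deduce the generalized Kähler Calabi–Yau conjecture of Apostolov, Fu, Streets and Ustinovskiy in full. The main new ingredient is an a priori estimate for pluriclosed flow that requires no Kähler background.

## 1. Introduction

Goto [Go] constructs generalized Kähler structures with a closed pure spinor from holomorphic Poisson structures on compact Kähler manifolds. The converse question is whether such structures can exist on a manifold that is not Kähler. Two conjectures address it.

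A complex manifold is *Hermitian-symplectic* if it carries a closed real 2-form whose $(1,1)$-part $\omega$ is positive. Then $\partial\omega$ is $\bar\partial$-exact. Generalized Kähler manifolds of symplectic type, which include Goto's, are Hermitian-symplectic.

* **Streets–Tian conjecture** [ST1]. Every compact Hermitian-symplectic manifold is Kähler.
* **Generalized Kähler Calabi–Yau conjecture** [AFSU, Conjectures 1.1 and 1.2]. If a compact generalized Kähler structure is defined by two global closed pure spinors, its generalized Kähler class contains a unique solution of Gualtieri's Calabi–Yau equation. This solution is Kähler and Ricci-flat, and generalized Kähler–Ricci flow converges to it.

**Previous results.** The first conjecture is known for surfaces [LZ, ST1], for Fujiki class $\mathcal C$ [Ch], for twistor spaces [V], and for various locally homogeneous spaces (see [EFV, CC]).

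For the second, [AFSU] proves uniqueness and rigidity of solutions. It also proves convergence of the flow when a solution is assumed to exist. The nondegenerate case was posed in [AS]. The strongest result so far is due to Streets [S2]: pluriclosed flow converges on every compact manifold with $c_1=0$ that is already known to be Kähler. His estimates use the Kähler background.

**New results.** We remove the Kähler hypothesis. All manifolds are connected. For a smooth positive volume form $\mu$, write $\operatorname{Ric}(\mu)=-i\partial\bar\partial\log\mu$. The bundle $-K_M$ is *semipositive* if $\operatorname{Ric}(\mu)\ge0$ for some $\mu$. Let $\rho_B$ denote the Bismut–Ricci form.

**Theorem A.** *Let $M$ be a compact complex $n$-fold with a volume form $\mu$ such that $\operatorname{Ric}(\mu)\ge0$. Let $\omega_0$ be a Hermitian metric such that $\partial\omega_0$ is $\bar\partial$-exact. Then the solution of*
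$$\partial_t\omega=-\rho_B^{1,1}(\omega)+\operatorname{Ric}(\mu),\qquad \omega(0)=\omega_0,$$
*exists for all time. It converges exponentially in $C^\infty$ to a Kähler metric in the Aeppli class of $\omega_0$, whose volume form is a constant multiple of $\mu$.*

**Corollary B.** *The Streets–Tian conjecture holds whenever $-K_M$ is semipositive. In particular it holds whenever the first Bott–Chern class vanishes.*

**Theorem C.** *The generalized Kähler Calabi–Yau conjecture holds, including convergence of the flow, for spinors of any type and any background 3-form. In particular, every compact nondegenerate generalized Kähler structure is a Hamiltonian deformation of a hyperkähler structure.*

We do not prove the Streets–Tian conjecture without the hypothesis on $K_M$.

**Method.** Let $\Lambda$ be the maximum of $u=\operatorname{tr}_gg_0$. The Schwarz lemma bounds $\log\Lambda$ by a space-time integral of $u$ against a conjugate heat kernel. On a Kähler background, a potential controls that integral. We instead use entropy monotonicity to enlarge the heat kernel to an almost closed positive current. The velocity of the flow is the $(1,1)$-part of an exact form, so we can compare the masses of this current in $g$ and $g_0$. This bounds the integral by $\varepsilon\log\Lambda+C_\varepsilon$, and hence bounds $\Lambda$ (Sections 3–5). Section 6 treats infinite time, and Section 7 proves Theorem C.

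## 2. The flow

### Notation

Write $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$ and $dV=\omega^n/n!$. We use the Chern connection, with symbols $\Gamma^l_{ij}=g^{\bar kl}\partial_ig_{j\bar k}$. Its $(1,0)$-part is $\nabla$, and $\Delta=g^{\bar kj}\nabla_j\nabla_{\bar k}$. Repeated lower indices are summed in a unitary frame, and all norms are tensor norms. Put
$$T_{ij\bar k}=\partial_ig_{j\bar k}-\partial_jg_{i\bar k},\qquad \tau_i=T_{ij\bar j},\qquad Q_{i\bar j}=T_{ik\bar l}\overline{T_{jk\bar l}},\qquad S_{i\bar j}=-g_{l\bar j}g^{\bar qk}\partial_{\bar q}\Gamma^l_{ki}.$$
For a $(1,0)$-form $\eta$ and a tensor $N_{i\bar j}$, put
$$E(\eta)_{i\bar j}=\partial_{\bar j}\eta_i,\qquad (T_\eta)_{l\bar j}=\eta_i\overline{T_{ij\bar l}},\qquad (T\circ N)_i=T_{ij\bar l}N_{l\bar j},$$
$$N^*_{i\bar j}=\overline{N_{j\bar i}},\qquad N(\eta,\eta)=N_{i\bar j}\bar\eta_i\eta_j .$$
The following identities hold for every Hermitian metric:
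$$\langle T\circ N,\eta\rangle=\langle N,T_\eta\rangle,\qquad |T_\eta|^2=Q(\eta,\eta),\qquad (T_\eta)_{l\bar j}\eta_j=0,\tag{2.1}$$
$$\nabla_jN_{i\bar j}=\partial_i\operatorname{tr}N+(T\circ N)_i\quad\text{if }\partial_iN_{j\bar k}=\partial_jN_{i\bar k},\tag{2.2}$$
$$\Delta|\eta|^2=|\nabla\eta|^2+|E(\eta)|^2+2\operatorname{Re}\langle\Delta\eta,\eta\rangle+S(\eta,\eta),\tag{2.3}$$
$$\int\operatorname{tr}E(\eta)\,e^wdV=-\int\langle\eta,\tau+\partial w\rangle\, e^wdV\qquad(w\text{ real}).\tag{2.4}$$
Applying (2.4) with $w=0$ to $v\tau$ and to $\partial v$, for arbitrary real $v$, shows that $\operatorname{tr}E(\tau)$ is real.

Normalize $\mu(M)=1$, let $\chi\geq0$ be the Hermitian tensor of $\operatorname{Ric}(\mu)$, and define
$$\varphi=\log\frac{dV}{\mu},\qquad m=e^{-\varphi/2}dV=e^{\varphi/2}\mu,\qquad a=\tfrac12\partial\varphi-\tau,\qquad\sigma=\operatorname{tr}E(a).$$
Then $\sigma$ is real, and
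$$a_i=\Gamma^j_{ji}-\tfrac12\partial_i\log(\mu\det g),\qquad \int\operatorname{tr}E(\eta)\,dm=\int\langle\eta,a\rangle\,dm.\tag{2.5}$$

The flow in Theorem A is the strictly parabolic system $\dot g=-S+Q+\chi$; see [ST1]. Expansion in coordinates gives
$$(-S+Q+\chi-E(a)-E(a)^*)_{i\bar j}=g^{\bar lk}(g_{i\bar j,k\bar l}+g_{k\bar l,i\bar j}-g_{i\bar l,k\bar j}-g_{k\bar j,i\bar l}).$$
The right side is the trace of the closed form $\Psi=i\partial\bar\partial\omega$. Applying $i\partial\bar\partial$ shows that $\partial_t\Psi=\Delta\Psi$ up to lower-order terms linear in $\Psi$. Thus $\Psi=0$ is preserved, and on the maximal interval $[0,t_*)$,
$$\dot g=-S+Q+\chi=E(a)+E(a)^*.\tag{2.6}$$
For $\chi=0$ this is the description of pluriclosed flow as the gradient flow of the dilaton functional $m(M)$; compare [GGS].

By hypothesis $T_{ij\bar k}=\partial_{\bar k}b_{ij}$ at $t=0$, for some $(2,0)$-form $b$. We evolve $b$ by $\dot b=\partial a$, which preserves this identity.

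Write $\square=\partial_t-\Delta$, and let $P_{s,t}$ be the heat propagator from time $s$ to time $t$. Constants $C$ may depend on the initial data, but not on $t$.

### Evolution equations

Apart from the assertions about $a$, the next lemma adapts identities of Streets [S1].

**Lemma 2.1.** *Let $u=\operatorname{tr}_gg_0$. Then*
$$\square\varphi=|T|^2,\qquad \square|b|^2\le-|\nabla b|^2-|T|^2,\qquad \square\log u\le C_0u,\tag{2.7}$$
$$\dot a=\Delta a+T\circ E(a)^*,\qquad \Theta:=-\square|a|^2\ge|\nabla a|^2+|E(a)^*-T_a|^2.\tag{2.8}$$
*If $\gamma$ is a family of $\partial$-closed $(1,0)$-forms with $\dot\gamma=\partial\operatorname{tr}E(\gamma)$, then*
$$\square|\gamma|^2\le-|\nabla\gamma|^2-|E(\gamma)+T_\gamma|^2.\tag{2.9}$$
*For $s\le t$ and real functions $v$,*
$$|a_t|\le P_{s,t}|a_s|,\qquad |\partial P_{s,t}v|_{g_t}\le P_{s,t}|\partial v|_{g_s}.\tag{2.10}$$

*Proof.* Tracing (2.6) gives the equation for $\varphi$.

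The $(2,0)$-part of the Chern curvature vanishes. This gives $\partial_i\Gamma^l_{lj}-\partial_j\Gamma^l_{li}=\nabla_lT_{ij\bar l}$, that is, $\dot b=\Delta b$. By (2.3) and (2.6), every family of $(1,0)$-forms satisfies
$$\square|\eta|^2=-|\nabla\eta|^2-|E(\eta)|^2-(Q+\chi)(\eta,\eta)+2\operatorname{Re}\langle\dot\eta-\Delta\eta,\eta\rangle.\tag{2.11}$$
The same formula with two indices gives the inequality for $b$.

Next apply this computation to the identity, viewed as a holomorphic 1-form with values in $(T^{1,0}M,g_0)$. It gives $\square u\le-|\nabla\mathrm{id}|^2+C_0u^2$. Since $|\partial u|^2\le u|\nabla\mathrm{id}|^2$, the inequality for $\log u$ follows.

By (2.5), $\dot a_i=\nabla_j\dot g_{i\bar j}-\partial_i\sigma$. Applying (2.2) to $E(a)^*$ gives the equation for $a$. Applying (2.2) to $E(\gamma)$ gives $\dot\gamma=\Delta\gamma-T\circ E(\gamma)$. In both cases, complete the square in (2.11) using (2.1).

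Finally, the last identity in (2.1) gives
$$\partial_l|a|^2=(\nabla_la_j)\bar a_j+(E(a)^*-T_a)_{l\bar j}\,a_j.$$
Hence $|\partial|a|^2|^2\le2|a|^2\Theta$, so $\square|a|\le0$ wherever $a\ne0$. The same argument applies to $\gamma=\partial P_{s,t}v$, because $E(\gamma)$ is then Hermitian. The maximum principle gives (2.10). ∎

We have $\square\varphi\ge0$ and $\square(\varphi+|b|^2)\le0$, so $\varphi$ and $|b|$ are bounded. Also $\square\varphi^2=2\varphi|T|^2-2|\partial\varphi|^2$. Therefore $(1+t)|a|^2+\varphi^2+C|b|^2$ is a subsolution for large $C$. We obtain
$$|\varphi|+|b|\le C,\qquad \|a_t\|_\infty^2\le\frac C{1+t},\qquad |\nabla a|^2+|E(a)|^2\le C(\Theta+|T|^2|a|^2).\tag{2.12}$$
In particular $m$, $dV$ and $\mu$ are uniformly equivalent. Since $\dot m=\sigma m$, (2.5) gives, for every function $w$,
$$\frac d{dt}\int w\,dm=\int(\square w+|a|^2w)\,dm.\tag{2.13}$$

**Lemma 2.2.** *If $u$ is bounded on $M\times[0,t_*)$, then $t_*=\infty$. Moreover $g$ is uniformly equivalent to $g_0$ and bounded in every $C^k$.*

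*Proof.* Uniform equivalence follows from the bound on $\varphi$. The rest is the Calabi-type estimate of Jordan–Streets [JS], which we repeat to include $\chi$.

Give $\Lambda^{1,0}\oplus T^{1,0}$ the metric $|(\eta,X)|_G^2=|\eta+b(X,\cdot)|^2+|X|^2$. In the orthogonal splitting, the second fundamental form is $-T$. The traced curvature $S_G$ therefore has diagonal blocks $Q-S$ and $S-Q$, and off-diagonal block $-\Delta b$. Hence
$$G^{-1}\dot G=-S_G+K,$$
where $K=(-\chi)\oplus\chi$ in this splitting. Note that $K$ is a smooth function of $x$ and $G$.

Let $\Upsilon$ be the difference of the Chern connections of $G$ and $G_0$. First derivatives of $g$ and $b$ are $O(1+|\Upsilon|)$. The Bianchi identity and (2.2) give
$$\dot\Upsilon=\nabla(G^{-1}\dot G)=\Delta\Upsilon-T\circ E(\Upsilon)+O(1+|\Upsilon|).$$
Complete the square as in (2.9). The $S_G$ terms cancel the $\dot G$ terms up to $K$, so $\square|\Upsilon|^2\le C(1+|\Upsilon|^2)$. Directly, $\square\operatorname{tr}_{G_0}G\le C-C^{-1}|\Upsilon|^2$. The maximum principle applied to $|\Upsilon|^2+C'\operatorname{tr}_{G_0}G$ bounds $\Upsilon$.

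Each component of $g$ now solves a uniformly parabolic scalar equation with bounded right side. The Krylov–Safonov, $W^{2,p}$ and Schauder estimates bound all derivatives. A finite $t_*$ would then contradict maximality. ∎

## 3. Almost closed positive currents

By a *current* we mean a smooth nonnegative Hermitian tensor density $R^{i\bar j}$. It acts by $R(N)=\int R^{i\bar j}N_{i\bar j}$. Let $\beta(R)$ be the least constant such that
$$|R(E(\eta))|\le\beta(R)\,R(\eta\otimes\bar\eta)^{1/2}\quad\text{for all }(1,0)\text{-forms }\eta.$$
This number involves no metric, and it vanishes when $R$ is closed. Put $D(s,t)=\int_s^t\|a\|_\infty\,dt'$.

**Lemma 3.1.** *For a fixed current $R$,*
$$|R(g_s)^{1/2}-R(g_t)^{1/2}|\le\beta(R)\,D(s,t).$$

*Proof.* We have $a\otimes\bar a\le\|a\|_\infty^2g$. So (2.6) gives $|\frac d{dt}R(g)|\le2\beta(R)\|a\|_\infty R(g)^{1/2}$. ∎

By (2.4), a smooth positive probability measure $\nu$ determines a $(1,0)$-form $p$ with
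$$\int\operatorname{tr}E(\eta)\,d\nu=-\int\langle\eta,p\rangle\,d\nu.\tag{3.1}$$
Thus $\beta(g^{-1}\nu)^2=\int|p|^2d\nu$. For the Gaussian proportional to $e^{-|z|^2/r}$ on $\mathbb C^n$, this equals $n/r$.

The next lemma replaces the constant $n$ by an arbitrarily small one, by adding a radial term to the current. The construction is modelled on the Ahlfors length–area argument.

**Lemma 3.2.** *For $0<\varepsilon\le1$ there is $C_\varepsilon=C(n,\varepsilon)$ with the following property. Suppose that $r>0$ and a continuous function $e\ge0$ satisfy*
$$r|\nabla p|\le e,\qquad |rE(p)+g|\le e\,(1+\sqrt r\,|p|).$$
*Put $\delta^2=\int e^2d\nu$. Then there is a current $R\ge g^{-1}\nu$ with*
$$R(g)\le C_\varepsilon,\qquad\beta(R)^2\le\frac{\varepsilon+C_\varepsilon\delta^2}{r}.$$

*Proof.* Replacing $g$ by $g/r$ leaves $p$ unchanged. We may therefore assume $r=1$, and divide the resulting current by $r$.

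Let $\rho=|p|^2$, and define the $(1,0)$-vector field $X$ by $\eta(X)=\langle\eta,p\rangle$. The hypotheses give
$$\operatorname{tr}E(p)=-n+O\big(e(1+\rho)^{1/2}\big),\qquad \bar X\rho=-\rho+O\big(e(1+\rho)^{3/2}\big).$$
For a function $f(\rho)$, set $\mathcal Sf=\rho f'+(n-\rho)f$. Applying (3.1) to $wf(\rho)p$ gives, for every function $w$,
$$\Big|\int(f\,\bar Xw-w\,\mathcal Sf)\,d\nu\Big|\le C_n\int|w|\,e\,\big(|f|(1+\rho)^{1/2}+|f'|(1+\rho)^{3/2}\big)\,d\nu.\tag{3.2}$$

*Construction of $R$.* The function
$$f_0(\rho)=\exp(\rho)\,\rho^{-n}\int_0^\rho s^{n-1}\exp(-s)\,ds$$
is smooth and positive on $[0,\infty)$, and $\mathcal Sf_0=1$. Let $\zeta:[0,\infty)\to[0,1]$ be smooth and compactly supported. Put
$$f=\zeta^2f_0,\qquad R=(g^{-1}+f(\rho)\,X\otimes\bar X)\,\nu,\qquad h=\rho(1-\zeta^2)^2+4\rho^2\zeta'^2f_0 .$$
Let $\bar h$ be the mean of $h$ for the probability measure $\rho^{n-1}\exp(-\rho)\,d\rho/(n-1)!$. Then
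$$\bar h\le\int_0^\infty(1-\zeta^2)^2\rho^n\exp(-\rho)\,d\rho+4\int_0^\infty\rho\,\zeta'^2d\rho.$$
Choose $\zeta$ equal to $1$ on a long initial interval and decreasing slowly as a function of $\log\rho$. Then $\bar h\le\varepsilon/8$. Clearly $R(g)\le n+\sup\rho f\le C_\varepsilon$.

*Estimate of $\beta(R)$.* Take $w=\eta(X)$ in (3.2). Here $\bar Xw=X^i\bar X^j\partial_{\bar j}\eta_i+O(e|\eta||p|)$. Together with (3.1), this gives
$$|R(E(\eta))|\le\int|\eta(X)|\,|\mathcal Sf-1|\,d\nu+C_\varepsilon\int e|\eta|\,d\nu.$$
We have $\mathcal Sf-1=\zeta^2-1+2\rho\zeta\zeta'f_0$. So the first integrand is at most $h^{1/2}(|\eta|^2+f|\eta(X)|^2)^{1/2}$. Hence
$$\beta(R)\le H^{1/2}+C_\varepsilon\delta,\qquad\text{where }H=\int h(\rho)\,d\nu.$$

*Estimate of $H$.* We use Stein's method. The smooth function
$$\psi(\rho)=\exp(\rho)\,\rho^{-n}\int_0^\rho(h(s)-\bar h)\,s^{n-1}\exp(-s)\,ds$$
solves $\mathcal S\psi=h-\bar h$. The integral over $[0,\infty)$ vanishes, and $h(s)=s$ for large $s$. So $\psi$ is a polynomial in $1/\rho$ for large $\rho$. In particular $\psi=O(1)$ and $\psi'=O((1+\rho)^{-2})$.

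Apply (3.2) to $\psi$ with $w=1$, and use $\rho\le h+C_\varepsilon$. We get
$$H\le\bar h+C_\varepsilon\delta(1+H)^{1/2}\le\tfrac\varepsilon8+\tfrac\varepsilon8(1+H)+C_\varepsilon\delta^2.$$
Thus $H\le\varepsilon/2+C_\varepsilon\delta^2$, which proves the lemma. ∎

## 4. Entropy

We show that conjugate heat kernels satisfy the hypotheses of Lemma 3.2, with $\delta$ small at most scales. The formulas are of Perelman's type [P]; see [ST2] for pluriclosed flow. We derive the version we need.

Fix $(x,t_0)$, and holomorphic coordinates $z$ centred at $x$ and unitary there for $g_{t_0}$. Choose a smooth $\varrho\ge0$ that vanishes only at $x$ and equals $|z|^2$ near $x$. For small $\kappa\in(0,1)$, let $\nu_{t_0}$ be the probability measure proportional to $e^{-\varrho/\kappa}m$. For $t\le t_0$, define $\nu_t$ by
$$\int v\,d\nu_t=\int P_{t,t_0}v\,d\nu_{t_0}.$$
We call $\nu$ an *approximate kernel* at $(x,t_0)$. Each $\nu_t$ is a smooth positive probability measure, and
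$$\frac d{dt}\int w\,d\nu=\int\square w\,d\nu.\tag{4.1}$$
Taking $w=\varphi$ and $w=|a|^2$, and using (2.12), gives
$$\int_0^{t_0}\!\!\int(|T|^2+|\dot g|^2)\,d\nu\,dt\le C.\tag{4.2}$$

Write $\nu=e^\ell m$, so that $p=\partial\ell-a$. Define
$$r=\kappa+t_0-t,\qquad B=E(p)+\dot g+T_p,\qquad\mathcal E=\int\ell\,d\nu,$$
$$\mathcal F=\int(|\partial\ell|^2-|a|^2)\,d\nu=\int(|p|^2-2\sigma)\,d\nu,\qquad \mathcal W=r\mathcal F-\mathcal E-n\log r.$$

**Lemma 4.1.** *We have*
$$\dot{\mathcal E}=\mathcal F,\qquad \dot{\mathcal F}=\int\big(|\nabla p|^2+|B|^2+\chi(p,p)\big)\,d\nu,\qquad \operatorname{Re}\int\operatorname{tr}B\,d\nu=-\mathcal F+\tfrac12\int|T|^2d\nu.$$

*Proof.* Conservation of mass gives $\int(\dot\ell+\sigma)\,d\nu=0$. Hence
$$\dot{\mathcal E}=-\int(\sigma+\Delta\ell)\,d\nu=\operatorname{Re}\int\langle a+\partial\ell,p\rangle\,d\nu=\mathcal F.$$

For a fixed form $\eta$, (3.1) gives
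$$\int(-2\operatorname{Re}\operatorname{tr}E(\eta)-|\eta|^2)\,d\nu=\int(|p|^2-|p-\eta|^2)\,d\nu.$$
So we may differentiate $\int|p|^2d\nu$ by differentiating the left side with $\eta$ frozen at the current value of $p$. The function $\operatorname{tr}E(p)=\Delta\ell-\sigma$ is real. By (4.1) and (3.1),
$$\frac d{dt}\int|p|^2d\nu=\int\Big(2\operatorname{Re}\langle E(p),\dot g\rangle+\dot g(p,p)+\Delta|p|^2-2\operatorname{Re}\langle\partial\operatorname{tr}E(p),p\rangle\Big)d\nu,$$
$$-2\frac d{dt}\int\sigma\,d\nu=\int\Big(|\dot g|^2+2\operatorname{Re}\langle\dot a-\partial\sigma,p\rangle\Big)d\nu.$$
Add these, expand $\Delta|p|^2$ by (2.3), and use $\dot g+S=Q+\chi$. By (2.2) and (2.8),
$$\Delta p+\dot a-\partial(\operatorname{tr}E(p)+\sigma)=\Delta\partial\ell-\partial\Delta\ell+T\circ E(a)^*=T\circ(E(p)+\dot g).$$
Completing the square with (2.1) gives the formula for $\dot{\mathcal F}$.

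Finally, compare $\dot\varphi=2\sigma=\Delta\varphi-2\operatorname{tr}E(\tau)$ with (2.7). This gives $\operatorname{tr}E(\tau)=-\frac12|T|^2$. Since $\operatorname{tr}T_p=\langle p,\tau\rangle$, the last formula follows from (3.1). ∎

At $t=t_0$, Laplace's method gives $\kappa\mathcal F\to n$ and $\mathcal W\to2n+n\log2\pi-\frac12\varphi(x,t_0)$ as $\kappa\to0$. We always take $\kappa$ so small that $\kappa\mathcal F(t_0)\le n+1$ and $\mathcal W(t_0)\le C$.

Lemma 4.1 implies
$$\dot{\mathcal W}\ge r\int\big(|\nabla p|^2+|B+g/r|^2\big)\,d\nu-\int|T|^2d\nu.\tag{4.3}$$
The hypotheses of Lemma 3.2 hold at each time with
$$e=r|\nabla p|+r|B+g/r|+r|\dot g|+\sqrt r\,|T|.$$
By (4.2) and (4.3),
$$\int_{t_1}^{t_0}\frac{\delta^2}r\,dt\le C(1+t_0-t_1)-4\mathcal W(t_1).\tag{4.4}$$

Also $\frac d{dt}(r^2\mathcal F)=r\dot{\mathcal W}-n\ge-n-r\int|T|^2d\nu$. Integrating from $t$ to $t_0$ gives $\mathcal F\le C/r$. Therefore
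$$\int|p|^2d\nu_t\le\frac Cr+4\|a_t\|_\infty^2.\tag{4.5}$$

## 5. The main estimate and long-time existence

**Proposition 5.1.** *Suppose $D(0,t_*)<\infty$. Suppose also that there are constants $r_1,r_2,C_1>0$ with the following property. For every $t_0$ sufficiently close to $t_*$, there is $t_1\ge0$ with $r_1\le t_0-t_1\le r_2$ such that all approximate kernels based at time $t_0$ satisfy $\mathcal W(t_1)\ge-C_1$. Then $u$ is bounded.*

*Proof.* Suppose not. Then there are points $(x,t_0)$, with $t_0\to t_*$, at which
$$\Lambda=u(x,t_0)=\max_{M\times[0,t_0]}u$$
is arbitrarily large. Let $\nu$ be an approximate kernel at such a point, and put $U(t)=\int u\,d\nu_t$.

At time $t$, let $R$ be the current from Lemma 3.2. By Lemma 3.1,
$$U(t)\le R(g_0)\le2R(g_t)+2\beta(R)^2D(0,t_*)^2.$$
After renaming $\varepsilon$, we obtain
$$U(t)\le\min\Big\{\Lambda,\ \frac\varepsilon r+C_\varepsilon\Big(1+\frac{\delta^2}r\Big)\Big\}.$$
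By (4.4), $\int_{t_1}^{t_0}\delta^2r^{-1}dt\le C$. These constants are independent of $x$, $t_0$ and $\kappa$.

Hence some $t_2\in[t_0-r_1,t_0-r_1/2]$ has $U(t_2)\le C_\varepsilon$. Use the first bound for $U$ where $r\le1/\Lambda$, and the second elsewhere. This gives
$$\int_{t_2}^{t_0}U\,dt\le\varepsilon\log\Lambda+C_\varepsilon.$$
By (2.7), (4.1) and Jensen's inequality,
$$\int\log u\,d\nu_{t_0}\le\log U(t_2)+C_0\int_{t_2}^{t_0}U\,dt\le C_0\varepsilon\log\Lambda+C_\varepsilon.$$
As $\kappa\to0$, the left side tends to $\log\Lambda$. Choosing $C_0\varepsilon\le\frac12$ bounds $\Lambda$, a contradiction. ∎

**Corollary 5.2.** *The flow exists for all time.*

*Proof.* Suppose $t_*<\infty$. Then $D(0,t_*)<\infty$ by (2.12). For $t_0\ge t_*/2$ take $t_1=0$. At that time $r\in[t_*/2,t_*+1]$, so the logarithmic Sobolev inequality of the fixed space $(M,g_0,m_0)$ bounds $\mathcal W(0)$ below. Proposition 5.1 and Lemma 2.2 give a contradiction. ∎

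## 6. Convergence

We now verify the hypotheses of Proposition 5.1 for $t_*=\infty$. Write $\|\cdot\|_2$ for the $L^2(g_t,m_t)$ norm, and $|\cdot|_0$ for the pointwise $g_0$-norm.

Apply (2.13) first to $w=1$ and then to $w=|b|^2$. This gives
$$\int_0^\infty\big(\|a\|_2^2+\|T\|_2^2+\|\nabla b\|_2^2\big)\,dt<\infty.\tag{6.1}$$
Since $\|a\|_\infty$ is nonincreasing, taking $w=|a|^2$ and using (2.12) gives
$$\int_t^\infty\|\dot g\|_2^2\,dt'\le C\|a_t\|_\infty^2.\tag{6.2}$$

**Lemma 6.1.** *Let $\lambda_i$ be the eigenvalues of $g$ relative to $g_0$, and put $V=\prod_i(1+\lambda_i)$. Then $\int(u+V)\,d\mu\le C$.*

*Proof.* By (2.5), the current $R=g_t^{-1}m_t$ has $\beta(R)=\|a_t\|_2\le C(1+t)^{-1/2}$. Also $D(0,t)\le C\sqrt t$. Lemma 3.1 therefore bounds $R(g_0)=\int u\,dm$.

Next we show that $\partial b=0$. The form $\partial b$ is independent of $t$. The bound on $\varphi$ gives $g\le Cu^{n-1}g_0$, so
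$$|\partial b|_0\le Cu^{3(n-1)/2}(|\nabla b|+|T|).$$
By (6.1) and the $L^1$ bound on $u$, the right side tends to zero in measure along a sequence of times. Hence $\partial b=0$.

It follows that $F=\omega-ib+i\bar b$ is closed. Its class is constant, because $\dot F=d(i\bar a-ia)$. A real 2-form with positive $(1,1)$-part $\omega'$ and $(2,0)$-part $\theta$ has top power
$$\sum_k\frac{n!}{k!^2(n-2k)!}\,\omega'^{\,n-2k}\wedge\theta^k\wedge\bar\theta^k\ \ge\ \omega'^{\,n}.$$
Therefore $\int(\omega_0+\omega_t)^n\le\int(F_0+F_t)^n=2^n\int F_0^n$. ∎

**Lemma 6.2.** *For $t\ge2$ we have $\|P_{t-1,t}v\|_\infty\le C\|v\|_{L^2(\mu)}$.*

*Proof.* Let $d$ be the distance function of $g_t$. Let $1\le L\le t/2$, and write $P=P_{t-L,t}$.

*Step 1: a Harnack inequality.* We use F.-Y. Wang's argument [W]. Let $c:[t-L,t]\to M$ be a minimizing $g_t$-geodesic from $y$ to $x$. Put $v_s=P_{t-L,s}v$ and $Y(s)=P_{s,t}(v_s^2)(c(s))$. By (2.10),
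$$Y'\le P_{s,t}\big(-2|\partial v_s|^2+C|c'|\,|v_s|\,|\partial v_s|\big)(c(s))\le C|c'|^2Y.$$
Hence $(Pv(x))^2\le P(v^2)(y)\exp(Cd(x,y)^2/L)$.

The segment inequality [ChC, Theorem 2.11] for the fixed metric $g_0$ gives
$$\iint d(x,y)\,d\mu\,d\mu\le C\int V^{1/2}d\mu\le C.$$
So there is a point $o$ with $\int d(o,\cdot)\,d\mu\le C$. A ball of bounded radius about $o$ then has $\mu$-measure at least $\frac12$. By (2.12) and (2.13), $\int P(v^2)\,d\mu\le C\int v^2d\mu$. Integrating the Harnack inequality over $y$ in this ball gives
$$(Pv(x))^2\le C\exp\big(Cd(o,x)^2/L\big)\int v^2d\mu.\tag{6.3}$$

*Step 2: if $v$ is 1-Lipschitz for $d$, then $|Pv-v|\le C_2\sqrt L$.* By approximation we may assume $v$ is smooth. Let $\nu$ be an approximate kernel at $(x,t)$. For $s\in[t-L,t]$, put $r=\kappa+t-s$. By (2.12) and (4.5),
$$\int|p|^2d\nu_s\le C/r,\qquad D(s,t)\le C\sqrt r.$$
Lemma 3.1 for $R=g_s^{-1}\nu_s$ now gives $\int\operatorname{tr}_{g_s}g_t\,d\nu_s\le C$. Since $|\partial v|_{g_s}^2\le C\operatorname{tr}_{g_s}g_t$,
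$$\Big|\frac d{ds}\int v\,d\nu_s\Big|=\Big|\int\langle\partial v,p\rangle\,d\nu_s\Big|\le Cr^{-1/2}.$$
Integrate in $s$ and let $\kappa\to0$.

*Step 3: the diameter is bounded.* Put $K=C_2+1$, and suppose $d(o,x)=K\sqrt L$ for some $x$. Take $v=\min\{d(o,\cdot),K\sqrt L\}$. Then $\int v^2d\mu\le CK\sqrt L$, while Step 2 gives $Pv(x)\ge\sqrt L$. By (6.3), $L\le C\sqrt L$.

Fix $L$ so large that this inequality fails. Then no such $x$ exists, so the diameter is at most $2K\sqrt L$ for all $t\ge2L$. It is also bounded for $t\le 2L$. Now apply (6.3) with time lag $1$. ∎

The next lemma says that $a$ is asymptotically orthogonal to each $\partial$-closed form. This replaces Hodge symmetry, which is not known in advance.

**Lemma 6.3.** *Let $\gamma$ be a smooth $\partial$-closed $(1,0)$-form. There are functions $w_t$, bounded in $L^2(\mu)$, such that*
$$\int\langle\gamma+\partial w_t,a_t\rangle\,dm=o(\|a_t\|_\infty)\qquad(t\to\infty).$$

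*Proof.* Solve $\dot w=\Delta w+\operatorname{tr}E(\gamma)$ with $w_0=0$, and put $\gamma_t=\gamma+\partial w_t$. By (2.9), $|\gamma_t|\le C$. By (2.9), (2.13) and (6.1),
$$\int_0^\infty\|E(\gamma_t)\|_2^2\,dt<\infty.$$
Since $|\gamma_t|_0^2\le CV$, the forms $\partial w_t$ are bounded in $L^2(g_0)$. After subtracting constants, the functions $w_t$ are bounded in $L^2(\mu)$.

Put $c(t)=\int\langle\gamma_t,a\rangle\,dm=\int\operatorname{tr}E(\gamma_t)\,dm$. Then $c(t)\to0$ by (2.12). We have $\square\operatorname{tr}E(\gamma_t)=-\langle E(\gamma_t),\dot g\rangle$, so (2.13) gives
$$|\dot c|\le C\|E(\gamma_t)\|_2\big(\|\dot g\|_2+\|a\|_\infty\|a\|_2\big).$$
Integrate from $t$ to $\infty$, using (6.1) and (6.2):
$$|c(t)|\le C\|a_t\|_\infty\Big(\int_t^\infty\|E(\gamma_s)\|_2^2\,ds\Big)^{1/2}.\qquad∎$$

We shall use the decomposition lemma of Fonseca–Müller–Pedregal [FMP, Lemma 1.2], transferred to $M$ by a partition of unity:

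> If $v_j$ is bounded in $W^{1,2}(M,g_0)$, then along a subsequence there are $\tilde v_j$, bounded in $W^{1,2}$, such that $|d\tilde v_j|_0^2$ is equi-integrable and $\mu\{d\tilde v_j\ne dv_j\}\to0$.

**Proposition 6.4.** *There is $c>0$ such that $\|a_t\|_\infty\le Ce^{-ct}$.*

*Proof.* Put $A(t)=\|a_t\|_2^2$. By (2.10) and Lemma 6.2,
$$\|a_s\|_\infty^2\le CA(t)\qquad\text{for }s\ge t+1\geq2.\tag{6.4}$$
It therefore suffices to show that $A(t+2)\le(1-c')A(t)$ for some $c'>0$ and all large $t$. Suppose instead that $t_j\to\infty$ and $A(t_j+2)>(1-1/j)A(t_j)$.

By (2.13), $\dot A\le-\int\Theta\,dm+\|a\|_\infty^2A$. Hence $A/A(t_j)\to1$ uniformly on $[t_j,t_j+2]$, and
$$\int_{t_j}^{t_j+2}\!\!\int\Theta\,dm\,dt=o(A(t_j)).$$
By (2.12), (6.1) and (6.4), we can choose $s_j\in[t_j+1,t_j+2]$ such that the forms $\eta_j=a_{s_j}/\|a_{s_j}\|_2$ satisfy
$$\|\eta_j\|_2=1,\qquad|\eta_j|\le C,\qquad\|E(\eta_j)\|_2+\|\partial\eta_j\|_2\to0.\tag{6.5}$$
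Here and below, unmarked norms, inner products and $m$ are taken at time $s_j$. We derive a contradiction by a div–curl argument in the spirit of [CDM].

By (2.5), for $v\in W^{1,2}$,
$$\Big|\int\langle\eta_j,\partial v\rangle\,dm\Big|=\Big|\int\bar v\,\big(\langle\eta_j,a\rangle-\operatorname{tr}E(\eta_j)\big)\,dm\Big|\le o(1)\,\|v\|_{L^2(\mu)}.\tag{6.6}$$
Together with Lemma 6.3, this gives
$$\int\langle\gamma,\eta_j\rangle\,dm\to0\quad\text{for each smooth $\partial$-closed }(1,0)\text{-form }\gamma.\tag{6.7}$$

Every $(k,0)$-form satisfies $|\cdot|_0^2\le V|\cdot|^2$. By Lemma 6.1 and (6.5), $\eta_j$ is bounded in $L^2(g_0)$, and $\partial\eta_j\to0$ in $L^1(g_0)$. Take the Hodge decomposition for $\partial$ with respect to $g_0$:
$$\eta_j=\gamma_j+\partial v_j+\xi_j.$$
The harmonic parts $\gamma_j$ are bounded in a finite-dimensional space. The functions $v_j$, normalized to have mean zero, are bounded in $W^{1,2}$. The form $\xi_j$ is obtained from $\partial\eta_j$ by a fixed pseudodifferential operator of order $-1$. Such an operator is bounded on $L^1$, so $\xi_j\to0$ in $L^1(g_0)$.

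Pass to a subsequence, let $\tilde v_j$ be given by the decomposition lemma, and put
$$f_j=\langle\eta_j-\gamma_j-\partial\tilde v_j,\ \eta_j\rangle.$$
By (6.5)–(6.7), $\int f_j\,dm\to1$.

Outside a set whose measure tends to zero, $|f_j|\le C|\xi_j|_0\,u^{1/2}$. Since $u$ is bounded in $L^1$, it follows that $f_j\to0$ in measure. Moreover
$$|f_j|\le C+C(1+|d\tilde v_j|_0)\,u^{1/2},$$
so the $f_j$ are equi-integrable, by Cauchy–Schwarz. Vitali's theorem gives $\int f_j\,dm\to0$, a contradiction. ∎

**Proof of Theorem A.** Proposition 6.4 gives $D(0,\infty)<\infty$.

For $t_0\ge2$, take $t_1=t_0-1$. By duality, Lemma 6.2 bounds the density $e^\ell$ of $\nu_{t_1}$ in $L^2(m)$. Jensen's inequality then gives $\mathcal E(t_1)\le C$. Since $\mathcal F\ge-\|a\|_\infty^2$, we obtain $\mathcal W(t_1)\ge-C$.

By Proposition 5.1 and Lemma 2.2, $g$ is uniformly equivalent to $g_0$ and bounded in every $C^k$. Interpolation shows that $a$ decays exponentially in every $C^k$. By (2.6), $\omega_t$ converges exponentially to a metric in the Aeppli class of $\omega_0$. The limit has $T=0$ by (6.1), so it is Kähler. It also has $a=0$, so its function $\varphi$ is constant. ∎

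Corollary B follows by taking $\omega_0$ to be the $(1,1)$-part of the taming form.

## 7. The generalized Kähler Calabi–Yau conjecture

Let $(\mathcal J_1,\mathcal J_2)$ be a generalized Kähler structure on a compact manifold of real dimension $2n$, twisted by a closed 3-form $H$. Suppose it is defined by global pure spinors $\psi_1,\psi_2$ that are closed for $d_H=d+H\wedge$. Let $(g,I_+,I_-)$ be the associated bihermitian structure, with fundamental forms $\omega_\pm$.

We first verify the hypotheses of Theorem A. No taming form is given here, and $H$ is not assumed exact.

**Proposition 7.1.** *For each of $I_\pm$, the canonical bundle is holomorphically trivial and $\partial\omega_\pm$ is $\bar\partial$-exact.*

*Proof.* After a $B$-field transform, which changes $H$ by an exact form, the generalized metric has eigenbundles $C_\pm=\{X\pm gX\}$. The annihilators of $\psi_1$ and $\psi_2$ are $L_+\oplus L_-$ and $L_+\oplus\bar L_-$, with $L_\pm\subset C_\pm\otimes\mathbb C$. The conclusion is unaffected by changing the signs of $I_\pm$. So we may assume that $L_\pm$ projects onto $T^{0,1}_{I_\pm}$.

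Put $U^{k,l}=\Lambda^k\bar L_+\cdot\Lambda^l\bar L_-\cdot\psi_1$. We use two results of Gualtieri.

1. The operator $d_H$ has four components, of bidegrees $(\pm1,0)$ and $(0,\pm1)$. The Laplacian of each is one quarter of the Laplacian of $d_H$ [Gu1].
2. Since $\psi_1$ is closed, the map $x\mapsto x\cdot\psi_1$ carries the Lie algebroid differential of $L_+\oplus L_-$ to the degree-raising part of $d_H$ [Gu2]. In particular, it identifies the Dolbeault complex $\Omega^{0,\bullet}(M,I_-)$ with $U^{0,\bullet}$, equipped with the $(0,1)$-component of $d_H$.

Write $\omega=\omega_+$, and take types of forms with respect to $I_+$. The bundle of forms annihilated by $L_+$ is
$$W=\bigoplus_lU^{0,l}=e^{-i\omega}\Lambda^{\bullet,0}.$$
By (1), $d_H$ maps sections of $W$ into $e^{-i\omega}(\Lambda^{\bullet,0}\oplus\Lambda^{\bullet,1})$. This forces $H=i(\bar\partial-\partial)\omega$. Hence $e^{-i\omega}\gamma\in W$ is $d_H$-closed exactly when
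$$\partial\gamma=0,\qquad\bar\partial\gamma=2i\,\partial\omega\wedge\gamma.\tag{7.1}$$

The action of $C_-\otimes\mathbb C$ on $W$ is the standard spin representation of $T^{1,0}\oplus\Lambda^{1,0}$ on $\Lambda^{\bullet,0}$. Its Chevalley pairing is
$$(e^{-i\omega}\gamma,\ e^{-i\omega}\gamma')=(\gamma^\top\wedge\gamma')^{n,0},$$
where $\top$ reverses the order of products.

The pairing of two closed sections is holomorphic. Indeed, locally $\partial\omega=\bar\partial\theta$ for a $(2,0)$-form $\theta$. By (7.1), $e^{-2i\theta}\gamma$ is holomorphic, and multiplication by $e^{-2i\theta}$ preserves the pairing.

The annihilators of $\psi_1$ and $\psi_2$ in $C_-\otimes\mathbb C$ are transverse. So $\Omega=(\psi_1,\psi_2)$ is a nowhere vanishing holomorphic $n$-form for $I_+$. The same argument with $\psi_1$ and $\bar\psi_2$ trivializes the canonical bundle of $I_-$.

Now $\Omega=e^{-i\omega}\Omega$ is itself a closed section of $W$. Each of its components in $U^{0,l}$ is killed by the $(1,0)$-component of $d_H$. It is also killed by the adjoint of that operator, for degree reasons. By (1), each component is harmonic.

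Choose a nonzero component $x\cdot\psi_1\in U^{0,l}$. By (1) and (2), $[x]\ne0$ in $H^{0,l}(M,I_-)$. The canonical bundle of $I_-$ is trivial, so Serre duality gives $[y]\in H^{0,n-l}(M,I_-)$ with $[x\wedge y]\ne0$. By (1), we can choose the representative $y$ so that $y\cdot\psi_1=e^{-i\omega}\gamma$ is harmonic, and hence $d_H$-closed.

Let $\gamma_k$ denote the degree-$k$ part of $\gamma$. The pairing matches $U^{0,n-l}$ only with $U^{0,l}$. Therefore
$$\pm\gamma_0\,\Omega=(\Omega,\ y\cdot\psi_1)=\pm(\psi_1,\ (x\wedge y)\cdot\psi_1)\not\equiv0.$$
By (7.1), $\gamma_0$ is a nonzero constant and $\bar\partial\gamma_2=2i\gamma_0\,\partial\omega$. Thus $\partial\omega$ is $\bar\partial$-exact. The argument for $I_-$ is symmetric. ∎

**Proof of Theorem C.** Denote the two complex structures by $I$ and $J$. Gualtieri's Calabi–Yau equation asks that
$$\Phi=-\log\frac{\langle\psi_1,\bar\psi_1\rangle}{\langle\psi_2,\bar\psi_2\rangle}$$
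be constant, where the brackets denote the Mukai pairing. We use the following facts from [AFSU], which build on [ST3, GS].

* **(i)** The Bismut–Ricci form of $(g,I)$ is $\rho_I=-\frac12dJd\Phi$.
* **(ii)** In the gauge that fixes $I$, generalized Kähler–Ricci flow is pluriclosed flow for $(g,I)$. It is the exact canonical deformation generated by a constant multiple of $dJd\Phi$. In such a deformation, the velocities of $g$, of $J$ and of the $B$-field are linear in the generating 2-form, with coefficients algebraic in $g,I,J$.
* **(iii)** Generalized Kähler classes are the equivalence classes under exact canonical deformations. These deformations preserve the existence of global closed pure spinors.
* **(iv)** Each class contains at most one structure with $\Phi$ constant. For such a structure, $(g,I)$ and $(g,J)$ are Kähler and Ricci-flat.

By Proposition 7.1, Theorem A applies to $(M,I,\omega_I)$ with $\mu$ a constant multiple of $\Omega\wedge\bar\Omega$. Here $\operatorname{Ric}(\mu)=0$, so the flow of Theorem A is pluriclosed flow. Thus generalized Kähler–Ricci flow exists for all time, and $g_t$ converges exponentially to a Ricci-flat Kähler metric.

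In particular, $\rho_I\to0$ exponentially in $C^\infty$. By (i) and (ii), $J_t$ and the $B$-field also converge exponentially in $C^\infty$. Tracing (i) with $\omega_J$ gives an elliptic equation for $\Phi_t$ with converging coefficients and exponentially decaying right side. Hence $d\Phi_t\to0$ exponentially in $C^\infty$.

The substitution $t=s/(1-s)$ therefore turns the flow into a smooth exact canonical deformation on the closed interval $0\le s\le1$. By (iii), the limit lies in the initial class and has global closed pure spinors. It has $\rho_I=0$, so its function $\Phi$ is constant by (i) and the maximum principle. Fact (iv) gives uniqueness and the remaining assertions of the conjecture.

In the nondegenerate case, [AS, Theorem 1.4] states that uniform equivalence of the metrics along the flow yields a hyperkähler structure in the Hamiltonian deformation class. Theorem A supplies this uniform equivalence. ∎
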